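\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{ass}{Assumption}
\newcommand{\E}{\mathrm{E}}
\newcommand{\V}{\mathrm{Var}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[The Cost of Subsampling MCMC]{Subsampling MCMC Needs $\sqrt{\kappa}$ Passes Through the Data in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that data subsampling cannot give posterior sampling the savings that it gives optimization. Suppose that the log-posterior is a sum of $n$ smooth and strongly concave terms with condition number $\kappa$. In any dimension, its mode can be found with about $n+\sqrt{n\kappa}$ evaluations of individual terms. We prove that, once the dimension exceeds a polynomial in $n$ and $\kappa$, every algorithm needs at least a constant times $n\sqrt{\kappa}$ evaluations in the worst case to produce one posterior draw. This holds even if only the univariate marginals of the draw must be accurate, and even if the algorithm is given the mode, a warm start, derivatives of any fixed order and free, highly accurate control variates. In a dimension that is also polynomial in $T$, the cost of $T$ draws, or of an effective sample size of order $T$, is at least a constant times $Tn\sqrt{\kappa/\log(eT)}$. Consequently, variance reduced samplers cannot avoid a polynomial dependence on the dimension, although full-data samplers can.
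\end{abstract}

\maketitle

\section{Introduction}

Most of the effort in a Bayesian analysis of a large data set goes into evaluating the likelihood. Standard Markov Chain Monte Carlo (MCMC) visits all $n$ observations in each iteration, so that its cost is the product of $n$ and the number of iterations. The purpose of subsampling is to break this product: ideally one reads the full data a few times and carries out the many remaining iterations on small subsets. Our article asks whether this is possible in general for the best understood class of targets, those that are smooth and strongly log-concave.

\subsection*{Scalable MCMC}
\citet{QKVT} estimate the log-likelihood from a subsample, reduce the variance of the estimate by control variates, and use it in a pseudo-marginal algorithm. Control variates also drive the methods of \citet{BDH}, \citet{BFR} and \citet{CVBDD}. The savings are large when the number of parameters $p$ is fixed and $n$ grows, because the posterior then concentrates in a region where Taylor expansions are accurate. \citet{BDH} ask what subsampling can achieve outside this nearly Gaussian regime.

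\subsection*{Sampling versus optimization}
For optimization the answer is known, and does not involve the dimension. Suppose that the Hessian of each negative log-likelihood contribution lies between $I$ and $\kappa I$. Up to logarithmic factors, accelerated gradient descent finds the mode in $\sqrt\kappa$ passes through the data, that is, with $n\sqrt\kappa$ evaluations. Subsampling with control variates lowers this to $n+\kappa$ \citep{JZ}, and then to the optimal $n+\sqrt{n\kappa}$ \citep{AZ,WS}. If $n\ge\kappa$, a logarithmic number of passes is enough.

For sampling, \citet{LST} obtain the cost $n+\kappa(\sqrt{np}+p)$ and \citet{CCDR} improve it to $n+\kappa\sqrt{np}$, again up to logarithms. Until recently the powers of $p$ in these bounds were unremarkable, since all full-data samplers had them too. However, \citet{OAI} shows that $p^{o(1)}$ gradients suffice when $\kappa=2$, and \citet{Guo} extend this to $\kappa(p+\kappa)^{o(1)}$ gradients in general. Acceleration is also available: from a warm start, about $\sqrt\kappa\,p^{1/4}$ gradients suffice \citep{CCLZ,YGC}. It is therefore natural to hope that variance reduction carries over as well, so that a posterior draw costs $(n+\sqrt{n\kappa})p^{o(1)}$, or at least $(n+\mathrm{poly}(\kappa))p^{o(1)}$.

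\subsection*{Our contribution}
We prove that it does not. If $\kappa$ exceeds a constant and $p\ge(n\kappa)^8$, then every algorithm whose output is within total variation distance $1/10$ of the posterior needs, on some data set, an expected number of at least
\[
c\,n\sqrt\kappa
\]
evaluations, where $c>0$ is a universal constant. For $n\ge\kappa$, sampling thus needs of the order of $\sqrt\kappa$ passes or more, where optimization needs a logarithmic number. The algorithm need not be a Markov chain, it may choose observations and parameter values adaptively, and all its other computations are free.

The bound holds under conditions that are very favorable to subsampling. All observations have the same known mode. A warm start is supplied. Each evaluation returns all derivatives up to a fixed order. A control variate, whose Hessian is uniformly close to that of every observation, can be evaluated free of charge. Only the univariate marginals of the output need to be accurate. Moreover, the cost is not a one-off cost of burn-in: $T$ draws cost $T$ times as much, up to a factor $\sqrt{\log(eT)}$, when $p$ is also polynomially large in $T$.

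The proof starts from a distribution in which every coordinate is held below a common level by a steep wall, and moves one of the $p$ walls outwards. A typical point touches a fraction of about $\kappa^{-1/2}$ of the walls, so about $\sqrt\kappa$ well separated typical points are needed to find the wall that has moved. A slowly varying gate makes the change invisible at all other points, without destroying concavity. Finally, each observation carries a weak random field, and the gate opens only where at least half of these fields are unusually low. Posterior draws have this property automatically. An algorithm can only bring it about by evaluating a constant fraction of the data near each new point.

\subsection*{Related lower bounds}
\citet{Bet} describes the failure of naive subsampling in Hamiltonian Monte Carlo. \citet{JPS} prove no free lunch theorems for classes of subsampling Markov chains, under conditions on the chain and its control variates. \citet{CBL} and \citet{CCDR} give lower bounds for noisy gradient oracles, where, unlike for a finite sum, the noise cannot be removed by a pass through the data. \citet{Chewi} prove a bound of order $\sqrt\kappa$, up to logarithms, for a single Gaussian potential. To our knowledge, no earlier bound contains the product of $n$ and $\sqrt\kappa$.

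The closest work in technique is \citet{ZS}, which concerns a single potential. For $\kappa=2$ they combine Gaussian random fields, the shift in their values under the target, and smooth gates in the spirit of \citet{CDHS} to obtain a superpolylogarithmic bound in $p$. \citet{ZW} sharpen this bound, and both papers handle a warm start by a Gaussian change of measure. \citet{ZS} also hide mass in a rarely visited region to obtain a bound of order $\kappa$ for targets that are not log-concave. We use all of these devices, as well as the second moment argument known as quiet planting \citep{ACO,KZ}. Our additions are the moved wall, which hides a constant amount of mass within the log-concave class, and the use of one field per observation, which makes each new location cost a full pass.

\subsection*{Article outline}
Section~\ref{sec:family} defines the class of log-likelihoods and constructs a difficult family within it. Section~\ref{sec:cost} describes the algorithms and states the lower bound. Section~\ref{sec:appl} applies the bound to existing methods, and Section~\ref{sec:concl} concludes. The supplement follows the references. Section~\ref{sec:check} verifies that the family satisfies our assumptions and Section~\ref{sec:proofs} contains the remaining proofs.

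\section{Log-likelihoods That Resist Subsampling}\label{sec:family}

\subsection{Log-likelihood contributions and control variates}

Let $\ell_i(\theta)$ be the log-likelihood contribution of observation $i$, where $\theta\in\R^p$. Any prior is absorbed into these terms, so that the posterior is
\[
\pi(\theta)\propto\exp\Big(\sum_{i=1}^n\ell_i(\theta)\Big).
\]
We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix.

\begin{ass}\label{ass:concave}
Each $\ell_i$ is infinitely differentiable and $I\preceq-\nabla^2\ell_i(\theta)\preceq\kappa I$ for all $\theta$.
\end{ass}

This is the usual setting for variance reduction. The next assumption, in which $N\ge1$ is an integer, makes sampling easier and hence makes a lower bound stronger.

\begin{ass}\label{ass:cv}
There is an infinitely differentiable control variate $q$ such that
\begin{enumerate}
\item $\|\nabla^2\ell_i(\theta)-\nabla^2q(\theta)\|\le1/N$ for all $i$ and $\theta$;
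\item $\ell_1(\theta)=\dots=\ell_n(\theta)=q(\theta)=-\|\theta\|^2$ in a neighborhood of the origin.
\end{enumerate}
\end{ass}

We call $(\ell_1,\dots,\ell_n,q)$ an \emph{admissible problem} if both assumptions hold. Two more integers enter the analysis: the number $T\ge1$ of draws that are required, and the order $r\ge0$ of the derivatives that an evaluation returns. The construction assumes that
\begin{equation}\label{eq:regime}
\kappa\ge C_r\log(eT)\qquad\text{and}\qquad p\ge(n\kappa TN)^8,
\end{equation}
where $C_r$ is a sufficiently large constant that depends only on $r$. The letter $C$ denotes a universal constant that may change from line to line. A term is $o(1)$ if, for fixed $r$, it tends to zero as $p\to\infty$ uniformly under \eqref{eq:regime}. Since $p\ge C_r$, we may and do assume that $p$ exceeds any threshold depending only on $r$.

\subsection{A product distribution with soft walls}

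We work with the rescaled parameter $x\coloneqq\sqrt{2n}\,\theta$. Let $\phi$ and $\Phi$ be the standard normal density and distribution function. Fix a nondecreasing and infinitely differentiable function $S$ with $S=0$ on $(-\infty,0]$, $S=1$ on $[1,\infty)$ and $S'\le2$. Put $\lambda\coloneqq\sqrt{\kappa/8}$ and define $b>0$ by
\[
\Phi(b+3)-\Phi(b)=\frac{2}{5T}.
\]
The wall at $b$, and the change caused by moving it to $b+3$, are
\[
w(z)\coloneqq\int_0^{\lambda(z-b)}S(u)\,du,\qquad \Delta(z)\coloneqq w(z)-w(z-3).
\]
Both vanish for $z\le b$, and
\begin{equation}\label{eq:wall}
0\le w''\le\kappa/4,\qquad 0\le\Delta\le3\lambda,\qquad 0\le\Delta'\le\lambda .
\end{equation}
Let $\omega_0$ and $\omega_1$ be the distributions on $\R$ with densities proportional to $\phi(z)e^{-w(z)}$ and $\phi(z)e^{-w(z-3)}$. The first lemma says that $\omega_0$ rarely comes near the wall, whereas $\omega_1$ is beyond it much more often. Its proof is in Section~\ref{sec:proofs}.

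\begin{lemma}\label{lem:wall}
There is a universal constant $C_*\ge1$ such that, with
\[
\beta\coloneqq\frac{C_*}{T}\sqrt{\frac{\log(eT)}{\kappa}},
\]
the following hold.
\begin{enumerate}
\item $\omega_0([b-2/\lambda,\infty))\le\beta$.
\item $2/(5T)\le\omega_1((b,\infty))\le0.43$.
\item The densities of $\omega_0$ and $\omega_1$ are at most $2\phi$ on $\R$, and at least $\phi$ on $(-\infty,0]$.
\end{enumerate}
\end{lemma}

Taking $C_r\ge10^8C_*^2$, we have
\begin{equation}\label{eq:beta}
\frac{1}{T\sqrt\kappa}\le\beta\le\frac{10^{-4}}{T}.
\end{equation}
Let $\nu_0\coloneqq\omega_0^{\otimes p}$. For $j=1,\dots,p$, let $\nu_j$ be the same product with its $j$th factor replaced by $\omega_1$.

\subsection{Random fields and the gate}

Define a radius $R$, a correlation length $\eta$, an amplitude $s$ and a threshold $\tau$ by
\begin{equation}\label{eq:scales}
R^2\coloneqq\frac{p}{nTN\kappa^{3/2}\log p},\quad
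\eta^2\coloneqq\frac{R^2}{T\sqrt\kappa\,\log^2p},\quad
s\coloneqq\frac{\eta^2}{N\sqrt p\,\log p},\quad
\tau\coloneqq\frac{s^2}{4n}.
\end{equation}
Let $G$ be the centered stationary Gaussian field on $\R^p$ with covariance $\exp(-\|y-y'\|^2/2)$. Explicitly,
\begin{equation}\label{eq:series}
G(y)=e^{-\|y\|^2/2}\sum_{\alpha}\xi_\alpha\frac{y^\alpha}{\sqrt{\alpha!}},
\end{equation}
where $\alpha$ runs over multi-indices and the $\xi_\alpha$ are independent standard normal variables. The field is almost surely smooth. Take independent copies $G_1,\dots,G_n$ and put $g_i(x)\coloneqq sG_i(x/\eta)$ and $g\coloneqq(g_1,\dots,g_n)$. The covariance of $g_i$ is $s^2K$, where
\[
K(x,x')\coloneqq\exp\big(-\|x-x'\|^2/(2\eta^2)\big).
\]
We restrict the fields to a shell by setting
\[
h_i\coloneqq\zeta g_i,\qquad \zeta(x)\coloneqq S\big(8\|x\|^2/p-1\big)\,S\big(4-\|x\|^2/p\big).
\]

The gate depends on a smoothed count of the coordinates that are near or beyond their walls, and on a smoothed proportion of the fields that are low:
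\[
U(x)\coloneqq\sum_{l=1}^pS\big(\lambda(x_l-b)+2\big),\qquad
H(x)\coloneqq\frac1n\sum_{i=1}^nS\Big(-\frac{h_i(x)}{\tau}-1\Big).
\]
It is the function
\[
\chi\coloneqq\chi_1\chi_2,\qquad
\chi_1\coloneqq S\Big(3-\frac{U}{\beta p}\Big),\qquad \chi_2\coloneqq S(4H-2).
\]
We call $x$ \emph{open} if it lies in the closure of $\{\chi>0\}$. The definitions give
\begin{align}
U(x)\le2\beta p\text{ and }\max_i h_i(x)\le-2\tau\quad&\Longrightarrow\quad\chi(x)=1,\label{eq:fullyopen}\\
x\text{ is open}\quad&\Longrightarrow\quad U(x)\le3\beta p\text{ and }\#\{i:g_i(x)<-\tau\}\ge n/2.\label{eq:open}
\end{align}
For \eqref{eq:open}, note that $H\ge1/2$ at open points by continuity, and that $0\le\zeta\le1$.

Each realization of $g$ defines $p+1$ problems. Let
\[
f_0(x)\coloneqq\frac{\|x\|^2}{2}+\sum_{l=1}^pw(x_l),\qquad
f_j(x)\coloneqq f_0(x)-\chi(x)\Delta(x_j),\quad j=1,\dots,p.
\]
For $j=0,\dots,p$, \emph{problem $j$} is
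\begin{equation}\label{eq:problem}
\ell_i(\theta)\coloneqq-\frac{f_j(x)+h_i(x)}{n},\qquad q(\theta)\coloneqq-\frac{f_j(x)}{n},\qquad x=\sqrt{2n}\,\theta .
\end{equation}
The next lemma is proved in Section~\ref{sec:check}.

\begin{lemma}\label{lem:admissible}
With probability $1-o(1)$, all the problems $0,\dots,p$ are admissible.
\end{lemma}

In that case each $\ell_i$ has its maximum value $0$ at the origin, so it is the log-probability of a success in a binary response model.

\subsection{Properties of the posteriors}

In terms of $x$, the posterior of problem $j$ is
\[
\pi_j\propto e^{-V_j},\qquad V_j\coloneqq f_j+\frac1n\sum_{i=1}^nh_i .
\]
The following lemma shows that the fields and the gate hardly affect the probability of an event that is specified in advance. It also shows that each field has a dip of depth $4\tau$ at a posterior draw, which is what opens the gate. The proof is in Section~\ref{sec:proofs}.

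\begin{lemma}\label{lem:posterior}
The posteriors have the following properties.
\begin{enumerate}
\item $\E|\pi_j(A)-\nu_j(A)|\le Cp^{-7/8}$ for each $j=0,\dots,p$ and each nonrandom Borel set $A$.
\item Suppose that $X_0\sim\pi_0$ given $g$. The law of $(g,X_0)$ is within total variation distance $Cp^{-7/8}$ of the \emph{planted law}, under which
\[
X_0\sim\nu_0,\qquad g_i(x)=sG_i'(x/\eta)-4\tau K(X_0,x),
\]
where $G_1',\dots,G_n'$ are copies of $G$, independent of each other and of $X_0$.
\end{enumerate}
\end{lemma}

\section{The Cost of Subsampling MCMC}\label{sec:cost}

\subsection{Algorithms and their computational cost}

An algorithm knows $n,p,\kappa,T,N$ and $r$. It receives a \emph{warm start}, by which we mean one draw from an unspecified distribution whose density with respect to the posterior is at most $2$. It then makes queries of two kinds.
\begin{enumerate}
\item A \emph{data query} $(i,\theta)$ returns $\ell_i(\theta)$ and all partial derivatives of $\ell_i$ at $\theta$ up to order $r$. It costs one unit.
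\item A \emph{control variate query} $\theta$ returns the same information about $q$. Up to $N$ such queries are allowed, and they are free.
\end{enumerate}
Each query, the decision to stop and the output are arbitrary measurable functions of the warm start, the earlier answers and an independent random seed. There is no restriction on memory or arithmetic. The computational cost $\CC$ is the supremum, over admissible problems and warm start distributions, of the expected number of data queries. Thus $\CC/n$ is the number of passes through the data.

\subsection{The lower bound}

\begin{thm}\label{thm:main}
There is a universal constant $c>0$, and for each $r$ a constant $C_r$, such that the following is true whenever \eqref{eq:regime} holds. Suppose that an algorithm has one of the following two properties for all admissible problems and warm starts.
\begin{enumerate}
\item It returns $\theta^{(1)},\dots,\theta^{(T)}$ such that, for each coordinate $j$, the law of $(\theta_j^{(1)},\dots,\theta_j^{(T)})$ is within total variation distance $1/10$ of the law of $T$ independent draws from the marginal posterior of $\theta_j$.
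\item It returns estimates $\wh P_j(z)$ of the posterior probabilities $P_j(z)\coloneqq\pi(\theta_j>z)$ with effective sample size $10T$, in the sense that for all $j$ and $z$
\[
\E\big[(\wh P_j(z)-P_j(z))^2\big]\le\frac{P_j(z)(1-P_j(z))}{10T}.
\]
\end{enumerate}
Then
\[
\CC\ge c\,T\,n\sqrt{\frac{\kappa}{\log(eT)}}.
\]
\end{thm}

The proof is in Section~\ref{sec:proofs}, as is that of the next corollary, which specializes the theorem to the standard problem of sampling from a finite sum.

\begin{corollary}\label{cor:main}
Consider algorithms that use data queries of order $r$ and return a draw within total variation distance $1/10$ of $\pi$ whenever Assumption~\ref{ass:concave} holds. They may be given the mode and a warm start.
\begin{enumerate}
\item If $\kappa\ge C_r$ and $p\ge(n\kappa)^8$, then the worst case expected number of data queries is at least $c\,n\sqrt\kappa$.
\item Suppose that this number is $O\big((n\kappa^{\gamma}+n^u\kappa^v)\,p^{\delta}\big)$ for all $n$, $\kappa$ and $p$, where $0\le\gamma<1/2$, $0\le u<1$ and $v,\delta\ge0$. Then
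\[
\delta\ge\frac{(1/2-\gamma)(1-u)}{8(1-u+v)}>0.
\]
\end{enumerate}
\end{corollary}

Part (i) exceeds the cost of optimization by a factor of order $\min(\sqrt n,\sqrt\kappa)$, up to logarithms. This is exactly the factor that subsampling gains over accelerated gradient descent. Part (ii) rules out the costs $(n+\sqrt{n\kappa})p^{o(1)}$, $(n+\kappa\sqrt n)p^{o(1)}$ and $(n+\mathrm{poly}(\kappa))p^{o(1)}$. In particular, some power of $p$ must remain in the bounds of \citet{LST} and \citet{CCDR}.

In the other direction, \citet[Theorem~1]{Guo} show that for each fixed $\delta>0$, a sampler started at the mode reaches total variation distance $1/10$ with $O(\kappa(p+\kappa)^\delta)$ full-data gradients. For $p=\lceil(n\kappa)^8\rceil$, the optimal cost therefore lies between $c\,n\sqrt\kappa$ and $(n\kappa)^{1+o(1)}$, and the power of $n$ in part (i) is exact. We do not prove an upper bound that also matches the power of $\kappa$. Any full-data sampler that combines the accelerated rate $\sqrt\kappa$ with a factor $p^{o(1)}$ would provide one, and by Corollary~\ref{cor:main} would be optimal up to that factor among all subsampling algorithms in these dimensions.

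\subsection{What a subsample reveals}\label{sec:reveal}

Theorem~\ref{thm:main} rests on two more lemmas, both proved in Section~\ref{sec:proofs}. Since $G$ is analytic, closely spaced queries reveal derivatives of high order, and the decay of the covariance is not by itself enough to prevent extrapolation. The first lemma shows that extrapolation over a distance $R/\eta$ fails for every configuration of a limited number of queries.

\begin{lemma}\label{lem:extrapolate}
Let $y,y_1,\dots,y_t\in\R^p$ be nonrandom, with $t\le T\sqrt\kappa$ and $\|y-y_a\|\ge R/\eta$ for all $a$. Then
\[
\V\Big(\E\big[G(y)\,\big|\,\partial^\alpha G(y_a),\ |\alpha|\le r,\ a\le t\big]\Big)\le p^{-2r-2}.
\]
\end{lemma}

Now fix an algorithm and put
\[
Q\coloneqq\lfloor10^{-4}n/\beta\rfloor .
\]
In the \emph{reference run}, we draw $g$, draw the starting point $X_0$ from $\pi_0$, and run the algorithm on problem $0$. We stop it if it attempts more than $Q$ data queries or more than $N$ control variate queries. The run is then defined for all $g$, admissible or not; if the algorithm has no rule for some answer, it stops. We say that coordinate $j$ is \emph{exposed} if the reference run makes a query, of either kind, at an open point $x$ with $x_j\ge b$. Only such a query can distinguish problem $j$ from problem $0$.

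\begin{lemma}\label{lem:exposed}
The expected number of exposed coordinates is at most $p/500$.
\end{lemma}

\section{Applications}\label{sec:appl}

This section assumes \eqref{eq:regime} and that the method under discussion is tuned to have property (i) or (ii) of Theorem~\ref{thm:main}. All conclusions concern the worst case.

\subsection{Pseudo-marginal subsampling}
The parameter expanded control variates of \citet{BDH} and \citet{QKVT} cost $n$ data queries with $r=2$ for each choice of the expansion point. An iteration with subsample size $m$ costs $m$ more. If the expansion point is chosen $B$ times and there are $L$ iterations, then on some admissible problem
\[
\E[Bn+Lm]\ge\frac c2\,T\,n\sqrt{\kappa/\log(eT)}.
\]
Correlated and block updates of the subsample only change which queries are made, so the bound also applies to them. There is no conflict with the error rates of \citet{QKVT}, which hold $p$ fixed while $n$ grows.

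\subsection{Stochastic gradient and piecewise deterministic samplers}
Stochastic gradient Langevin and Hamiltonian methods use data queries with $r=1$. The same is true of subsampled zig-zag samplers \citep{BFR} whose thinning bounds are computed from $\kappa$ and earlier queries. Theorem~\ref{thm:main} covers them regardless of how they store past gradients, recenter their control variates, weight the observations or correct their bias.

\subsection{Surrogate likelihoods}
Take $n=T=1$ and regard $q$ as a cheap surrogate for an expensive log-likelihood, as in delayed acceptance. Given any $k\ge1$, let $N=\lceil\kappa^k\rceil$. The Hessian of the surrogate is then uniformly correct to within $\kappa^{-k}$, and the surrogate can be evaluated $\kappa^k$ times for free. Nevertheless, $c\sqrt\kappa$ evaluations of the expensive log-likelihood are needed, in a dimension that is polynomial in $\kappa$.

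\section{Conclusions and Future Research}\label{sec:concl}

We show that, in high dimensions, sampling from a sum of $n$ smooth and strongly concave log-likelihood contributions requires at least a constant times $\sqrt\kappa$ passes through the data. The bound applies to all algorithms that access the data through pointwise evaluations, it already holds for univariate marginals, and up to a logarithmic factor it must be paid for every effective draw. The dimension-free gains of variance reduction in optimization therefore have no counterpart in sampling. A guarantee of fewer passes must use either a bound on the dimension or more structure than smoothness and concavity.

Our examples have many more parameters than observations, and we have not optimized the exponent $8$ or the constants. The sampler of \citet{CCDR} needs only a polylogarithmic number of passes when $p\le n/\kappa^2$, so the transition lies between this value and $(n\kappa)^8$. It would be valuable to locate it. It would also be of interest to extend the bound to algorithms that can exactly optimize, or sample from, the posterior of a subset of the data.

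\begin{thebibliography}{99}

\bibitem[Achlioptas and Coja-Oghlan(2008)]{ACO}
Achlioptas, D. and Coja-Oghlan, A. (2008). Algorithmic barriers from phase transitions. In \emph{IEEE Symposium on Foundations of Computer Science}.

\bibitem[Allen-Zhu(2017)]{AZ}
Allen-Zhu, Z. (2017). Katyusha: the first direct acceleration of stochastic gradient methods. In \emph{ACM Symposium on Theory of Computing}.

\bibitem[Adler and Taylor(2007)]{AT}
Adler, R. J. and Taylor, J. E. (2007). \emph{Random Fields and Geometry}. Springer.

\bibitem[Bardenet et~al.(2017)]{BDH}
Bardenet, R., Doucet, A., and Holmes, C. (2017). On Markov chain Monte Carlo methods for tall data. \emph{Journal of Machine Learning Research}, 18.

\bibitem[Betancourt(2015)]{Bet}
Betancourt, M. (2015). The fundamental incompatibility of Hamiltonian Monte Carlo and data subsampling. arXiv:1502.01510.

\bibitem[Bierkens et~al.(2019)]{BFR}
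Bierkens, J., Fearnhead, P., and Roberts, G. (2019). The zig-zag process and super-efficient sampling for Bayesian analysis of big data. \emph{Annals of Statistics}, 47.

\bibitem[Carmon et~al.(2020)]{CDHS}
Carmon, Y., Duchi, J. C., Hinder, O., and Sidford, A. (2020). Lower bounds for finding stationary points I. \emph{Mathematical Programming}, 184.

\bibitem[Chatterji et~al.(2022)]{CBL}
Chatterji, N. S., Bartlett, P. L., and Long, P. M. (2022). Oracle lower bounds for stochastic gradient sampling algorithms. \emph{Bernoulli}, 28.

\bibitem[Chen et~al.(2026a)]{CCDR}
Chen, F., Chewi, S., Daskalakis, C., and Rakhlin, A. (2026a). High-accuracy log-concave sampling with stochastic queries. arXiv:2602.14342.

\bibitem[Chen et~al.(2026b)]{CCLZ}
Chen, F., Chewi, S., Lu, J., and Zhang, M. S. (2026b). Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905.

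\bibitem[Chewi et~al.(2024)]{Chewi}
Chewi, S., de Dios Pont, J., Li, J., Lu, C., and Narayanan, S. (2024). Query lower bounds for log-concave sampling. \emph{Journal of the ACM}, 71.

\bibitem[Cornish et~al.(2019)]{CVBDD}
Cornish, R., Vanetti, P., Bouchard-C\^ot\'e, A., Deligiannidis, G., and Doucet, A. (2019). Scalable Metropolis--Hastings for exact Bayesian inference with large datasets. In \emph{International Conference on Machine Learning}.

\bibitem[Guo et~al.(2026)]{Guo}
Guo, W., Yuan, B., He, Y., Liang, J., Tao, M., and Chen, Y. (2026). Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442.

\bibitem[Johndrow et~al.(2020)]{JPS}
Johndrow, J. E., Pillai, N. S., and Smith, A. (2020). No free lunch for approximate MCMC. arXiv:2010.12514.

\bibitem[Johnson and Zhang(2013)]{JZ}
Johnson, R. and Zhang, T. (2013). Accelerating stochastic gradient descent using predictive variance reduction. In \emph{Advances in Neural Information Processing Systems}.

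\bibitem[Krzakala and Zdeborov\'a(2009)]{KZ}
Krzakala, F. and Zdeborov\'a, L. (2009). Hiding quiet solutions in random constraint satisfaction problems. \emph{Physical Review Letters}, 102.

\bibitem[Lee et~al.(2021)]{LST}
Lee, Y. T., Shen, R., and Tian, K. (2021). Structured logconcave sampling with a restricted Gaussian oracle. In \emph{Conference on Learning Theory}.

\bibitem[OpenAI(2026)]{OAI}
OpenAI (2026). Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math.

\bibitem[Quiroz et~al.(2019)]{QKVT}
Quiroz, M., Kohn, R., Villani, M., and Tran, M.-N. (2019). Speeding up MCMC by efficient data subsampling. \emph{Journal of the American Statistical Association}, 114. arXiv:1404.4178.

\bibitem[Woodworth and Srebro(2016)]{WS}
Woodworth, B. and Srebro, N. (2016). Tight complexity bounds for optimizing composite objectives. In \emph{Advances in Neural Information Processing Systems}.

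\bibitem[Yuan et~al.(2026)]{YGC}
Yuan, B., Guo, W., and Chen, Y. (2026). Reflected proximal dynamics for accelerated high-accuracy log-concave sampling and beyond. arXiv:2610.16248.

\bibitem[Zhou and Suzuki(2026)]{ZS}
Zhou, H. and Suzuki, T. (2026). Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813.

\bibitem[Zou and Wang(2026)]{ZW}
Zou, Z. and Wang, M. (2026). The serial sampling exponent under functional inequalities. arXiv:2612.37448.

\end{thebibliography}

\clearpage
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}

\begin{center}
Supplement to `Subsampling MCMC Needs $\sqrt\kappa$ Passes Through the Data\\ in High Dimensions'
\end{center}

\section{Checking the Assumptions}\label{sec:check}

\subsection{Sizes of the scales}
Write $M\coloneqq n\kappa TN$, so that $M\le p^{1/8}$. By \eqref{eq:scales},
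\[
\eta^2=\frac{p}{nT^2N\kappa^2\log^3p},\qquad s=\frac{\sqrt p}{nT^2N^2\kappa^2\log^4p}.
\]
Hence, for large $p$,
\begin{equation}\label{eq:sizes}
1\le\eta^2\le\frac{p}{\log^3p},\qquad s^2\le\frac p2,\qquad
\frac\tau s=\frac{\sqrt p}{4M^2\log^4p}\ge p^{1/5},\qquad \beta p\ge p^{7/8},
\end{equation}
where the last inequality uses \eqref{eq:beta}. The gradients of the two factors of the gate will be of orders
\[
\epsilon_1\coloneqq\frac{\lambda}{\beta\sqrt p}\qquad\text{and}\qquad
\epsilon_2\coloneqq\frac{\eta}{N\tau}=\frac{4n^{5/2}T^3N^{5/2}\kappa^3\log^{13/2}p}{\sqrt p}.
\]
Since $1\le\lambda\le\sqrt\kappa$,
\begin{equation}\label{eq:slow}
\lambda\epsilon_1\le\frac{M^{3/2}}{\sqrt p}=o(1),\qquad
\lambda\epsilon_2\le\frac{4M^{7/2}\log^7p}{\sqrt p}\le\frac{4\log^7p}{p^{1/16}}=o(1).
\end{equation}
Finally, $Q\le n/\beta\le nT\sqrt\kappa$ and $4\lambda^2=\kappa/2$, so that
\begin{equation}\label{eq:budget}
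Q+N\le2nTN\sqrt\kappa,\qquad 4\lambda^2R^2(Q+N)\le\frac{p}{\log p}.
\end{equation}

\subsection{Bounds on the Hessians}
We use two standard facts about a centered continuous Gaussian process $Z$ on a compact index set \citep[Theorems~1.3.3 and~2.1.1]{AT}. Dudley's bound states that $\E\sup Z\le C\int_0^\infty\sqrt{\log\mathcal N(\varepsilon)}\,d\varepsilon$, where $\mathcal N(\varepsilon)$ is the covering number of the index set in the $L^2$ distance of the process. The Borell--TIS inequality states that $\Pr(\sup Z>\E\sup Z+a)\le\exp(-a^2/(2\sup\V Z))$ for $a>0$.

\begin{proof}[Proof of Lemma~\ref{lem:admissible}]
We first bound the fields. The covariance of $G$ is the characteristic function of $W\sim\mathrm N(0,I)$. For unit vectors $u_1,\dots,u_k$ with $k\le3$, H\"older's inequality therefore gives
\begin{equation}\label{eq:spectral}
\V\big(\partial_{u_1}\cdots\partial_{u_k}G(y)\big)=\E\prod_{a=1}^k\langle W,u_a\rangle^2\le15 .
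\end{equation}
For $k\in\{0,1,2\}$, consider $Z(y,u)\coloneqq\pm\partial_u^kG(y)$ on $\{\|y\|\le p,\ \|u\|=1\}$. By \eqref{eq:spectral}, its variance is at most $15$, and the $L^2$ distance between $Z(y,u)$ and $Z(y',u')$ is at most $C(\|y-y'\|+\|u-u'\|)$. Thus $\mathcal N(\varepsilon)\le(Cp/\varepsilon)^{2p}$ for $\varepsilon\le8$ and $\mathcal N(\varepsilon)=1$ for $\varepsilon>8$, so $\E\sup Z\le C\sqrt{p\log p}$. Apply the Borell--TIS inequality with $a=\sqrt p$, and take a union bound over the signs, the values of $k$ and the $n\le p$ fields. As $2\sqrt p/\eta\le p$, with probability $1-o(1)$,
\[
\|\nabla^kg_i(x)\|\le Cs\sqrt{p\log p}\;\eta^{-k}
\quad\text{for all } i,\ \ k\le2\ \text{ and }\ \|x\|\le2\sqrt p .
\]
We work on this event. The function $\zeta$ vanishes for $\|x\|\ge2\sqrt p$, and $\|\nabla^k\zeta\|\le Cp^{-k/2}\le C\eta^{-k}$ for $k\le2$. The product rule and the definition of $s$ give $\|\nabla^kh_i\|\le C\eta^{2-k}/(N\sqrt{\log p})$ on $\R^p$. In particular, for large $p$,
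\begin{equation}\label{eq:hbounds}
\|\nabla h_i\|\le\frac\eta N,\qquad\|\nabla^2h_i\|\le\frac1{4N}.
\end{equation}

Next we bound the gate. We have $\|\nabla U\|\le2\lambda\sqrt p$, and $\nabla^2U$ is diagonal with norm at most $C\lambda^2$. Hence
\[
\|\nabla\chi_1\|\le C\epsilon_1,\qquad
\|\nabla^2\chi_1\|\le C\Big(\epsilon_1^2+\frac{\lambda^2}{\beta p}\Big)\le C\epsilon_1^2 .
\]
Since $H$ is an average and $\eta\ge1$, \eqref{eq:hbounds} gives
\[
\|\nabla\chi_2\|\le C\epsilon_2,\qquad
\|\nabla^2\chi_2\|\le C\Big(\epsilon_2^2+\frac1{N\tau}\Big)\le C(\epsilon_2^2+\epsilon_2).
\]
It follows from \eqref{eq:slow} that $\lambda(\|\nabla\chi\|+\|\nabla^2\chi\|)=o(1)$, uniformly in $x$.

Let $e_1,\dots,e_p$ be the coordinate vectors. For $j\ge1$,
\begin{align*}
\nabla^2f_j={}&I+\sum_{l\ne j}w''(x_l)e_le_l^T+\big[(1-\chi)w''(x_j)+\chi w''(x_j-3)\big]e_je_j^T\\
&-\Delta'(x_j)\big(e_j\nabla\chi^T+\nabla\chi\,e_j^T\big)-\Delta(x_j)\nabla^2\chi .
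\end{align*}
By \eqref{eq:wall}, the first line lies between $I$ and $(1+\kappa/4)I$, as does $\nabla^2f_0$. The second line has norm at most $2\lambda\|\nabla\chi\|+3\lambda\|\nabla^2\chi\|\le1/4$. Together with \eqref{eq:hbounds} and $\kappa\ge6$, this yields
\[
\tfrac12I\preceq\nabla^2(f_j+h_i)\preceq\big(\tfrac32+\tfrac\kappa4\big)I\preceq\tfrac\kappa2I,\qquad j=0,\dots,p.
\]
By \eqref{eq:problem}, $-\nabla_\theta^2\ell_i=2\nabla_x^2(f_j+h_i)$ and $\nabla_\theta^2(q-\ell_i)=2\nabla_x^2h_i$. This proves Assumptions~\ref{ass:concave} and~\ref{ass:cv}(i). Near the origin $\zeta(x)$, $w(x_l)$ and $\Delta(x_j)$ all vanish, which gives Assumption~\ref{ass:cv}(ii).
\end{proof}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
The function $z\mapsto\Phi(z+3)-\Phi(z)$ decreases to zero on $[0,\infty)$ and exceeds $0.42$ at $z=1/5$. Thus $b$ is well defined, $b>1/5$ and $\Phi(b)>0.57$. The normalizing constants of $\phi(z)e^{-w(z)}$ and $\phi(z)e^{-w(z-3)}$ lie in $[1/2,1]$, and these functions equal $\phi(z)$ for $z\le b$ and $z\le b+3$, respectively. Parts (ii) and (iii) follow.

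For part (i), the inequality $2/(5T)\le e^{-b^2/2}$ gives $b^2\le2\log(eT)\le\lambda^2$, provided that $C_r\ge16$. On $[b,b+1/(1+b)]$ we have $\phi\ge e^{-3/2}\phi(b)$, so that
\[
\phi(b)\le e^{3/2}(1+b)\frac{2}{5T}\le\frac{C\sqrt{\log(eT)}}{T}.
\]
For $z\ge b-2/\lambda$ we have $\phi(z)\le\phi(b)e^{-b(z-b)}\le e^2\phi(b)$. Also $w(z)\ge\max\{0,\lambda(z-b)-1\}$, so the integral of $e^{-w}$ over $[b-2/\lambda,\infty)$ is at most $4/\lambda$. Hence $\omega_0([b-2/\lambda,\infty))\le8e^2\phi(b)/\lambda$, which is at most $\beta$ for a suitable $C_*$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:posterior}]
Fix $j$, put $\sigma^2\coloneqq s^2/n=4\tau$, and define the random measures
\begin{align*}
\wt\mu(dx)&\coloneqq\exp\Big(-\frac1n\sum_{i}g_i(x)-\frac{\sigma^2}2\Big)\nu_j(dx),\\
\mu(dx)&\coloneqq\exp\Big(-\frac1n\sum_{i}h_i(x)-\frac{\sigma^2}2-(1-\chi(x))\Delta(x_j)\Big)\nu_j(dx),
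\end{align*}
where the term with $\Delta$ is omitted if $j=0$. Since $w(x_j)-\chi\Delta(x_j)=w(x_j-3)+(1-\chi)\Delta(x_j)$, we have $\pi_j=\mu/\mu(\R^p)$. We write $\|\cdot\|_1$ for the total mass of the absolute value of a signed measure.

The field $n^{-1}\sum_ig_i$ has covariance $\sigma^2K$. For a nonrandom set $A$, it follows that $\E\wt\mu(A)=\nu_j(A)$ and
\[
\V\,\wt\mu(A)\le\E\big[e^{\sigma^2K(X,X')}-1\big],
\]
where $X$ and $X'$ are independent draws from $\nu_j$. By Lemma~\ref{lem:wall}(iii), the density of $\nu_j$ is at most one. A ball of radius $\sqrt{p/200}$ has volume at most $(2\pi e/200)^{p/2}\le e^{-p}$, so $\Pr(\|X-X'\|^2\le p/200)\le e^{-p}$. Outside this event, \eqref{eq:sizes} gives $K(X,X')\le\exp(-(\log^3p)/400)$. As $\sigma^2\le p/2$,
\begin{equation}\label{eq:secondmoment}
\V\,\wt\mu(A)\le e^{-p/2}+\exp\big(p\,e^{-(\log^3p)/400}\big)-1\le p^{-2}.
\end{equation}

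Let $P$ be the law of $g$ and consider the probability measure $\wt P(dg,dx)\coloneqq P(dg)\wt\mu(dx)$. Under $\wt P$ we have $x\sim\nu_j$. Tilting a Gaussian field by the exponential of a linear functional shifts its mean by its covariance with that functional, and leaves its covariance unchanged. Given $x$, the fields $g_i$ are therefore independent under $\wt P$, with covariance $s^2K$ and mean $-(s^2/n)K(x,\cdot)=-4\tau K(x,\cdot)$. For $j=0$, this shows that $\wt P$ is the planted law.

The measures $\mu$ and $\wt\mu$ agree outside the random set $B\coloneqq\{\zeta<1\}\cup\{\chi<1\}$. By \eqref{eq:fullyopen}, and because $g_i(x)\sim\mathrm N(-4\tau,s^2)$ under $\wt P$,
\[
\E\wt\mu(B)=\wt P(x\in B)\le\nu_j(\zeta<1)+\nu_j(U>2\beta p)+n\exp(-2\tau^2/s^2).
\]
By Lemma~\ref{lem:wall}(iii), each coordinate has second moment in $[1/2,2]$ and fourth moment at most $6$ under $\nu_j$. Since $\zeta=1$ when $1/4\le\|x\|^2/p\le3$, Chebyshev's inequality gives $\nu_j(\zeta<1)\le C/p$. Under $\nu_j$, the function $U$ is a sum of independent variables with values in $[0,1]$. By Lemma~\ref{lem:wall}(i) its mean, and hence its variance, is at most $\beta p+1$. Thus $\nu_j(U>2\beta p)\le C/(\beta p)$. Using \eqref{eq:sizes}, we obtain $\E\wt\mu(B)\le Cp^{-7/8}$.

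On $\{\zeta=1\}$ we have $\mu\le\wt\mu$. At any $x$, the expectation of $d\mu/d\nu_j$ is at most $\exp((\zeta(x)^2-1)\sigma^2/2)\le1$. Hence $\E\mu(B)\le\E\wt\mu(B)+\nu_j(\zeta<1)$, and so $\E\|\mu-\wt\mu\|_1\le Cp^{-7/8}$. Moreover,
\[
\|\pi_j-\mu\|_1=|1-\mu(\R^p)|\le|1-\wt\mu(\R^p)|+\|\mu-\wt\mu\|_1 .
\]
Applying \eqref{eq:secondmoment} with $A=\R^p$, we conclude that
\[
\E\|\pi_j-\wt\mu\|_1\le Cp^{-7/8}.
\]
For $j=0$ this is part (ii). Together with \eqref{eq:secondmoment}, it gives part (i).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extrapolate}]
We may assume that $t\ge1$ and, by stationarity, that $y=0$. For a polynomial $F(z)=\sum_\alpha c_\alpha z^\alpha$ on $\R^p$, define
\[
\xi(F)\coloneqq\sum_\alpha c_\alpha\sqrt{\alpha!}\,\xi_\alpha,\qquad
\|F\|_*^2\coloneqq\V\,\xi(F)=\sum_\alpha c_\alpha^2\,\alpha! .
\]
By \eqref{eq:series}, $G(0)=\xi(1)$ and $\E[\xi(F)G(z)]=F(z)e^{-\|z\|^2/2}$. Let $\rho\coloneqq\lceil(r+2)\log p\rceil$ and choose
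\[
F(z)\coloneqq\prod_{a=1}^t\bigg(1-\Big(\frac{\langle z,y_a\rangle}{\|y_a\|^2}\Big)^{\rho}\bigg)^{r+1}.
\]
This polynomial and its derivatives up to order $r$ vanish at each $y_a$. The centered Gaussian variable $\xi(F)$ is therefore independent of all the conditioning variables. Thus $G(0)$ and $\xi(1-F)$ have the same conditional expectation, and the variance in the lemma is at most $\|1-F\|_*^2$.

For any polynomial $F_1$ we have $\|F_1\|_*^2=(F_1(\partial)F_1)(0)$. For a product of $k$ linear forms, this gives
\[
\Big\|\prod_{l=1}^k\langle u_l,z\rangle\Big\|_*^2=\sum_{\varsigma}\prod_{l=1}^k\langle u_l,u_{\varsigma(l)}\rangle\le k!\prod_{l=1}^k\|u_l\|^2,
\]
where $\varsigma$ runs over the permutations of $\{1,\dots,k\}$. Put $t'\coloneqq t(r+1)$. For each $k=1,\dots,t'$, the expansion of $1-F$ contains $\binom{t'}{k}$ terms that are, up to sign, products of $k\rho$ linear forms with coefficient vectors of norm at most $\eta/R$. For large $p$,
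\[
R^2/\eta^2=T\sqrt\kappa\,\log^2p\ge e^2t'\rho\qquad\text{and}\qquad t'e^{-\rho}\le\tfrac12p^{-r-1}.
\]
Using $(k\rho)!\le(t'\rho)^{k\rho}$, we obtain
\[
\|1-F\|_*\le\sum_{k=1}^{t'}(t')^k\Big(\frac{\eta\sqrt{t'\rho}}{R}\Big)^{k\rho}
\le\sum_{k\ge1}(t'e^{-\rho})^k\le p^{-r-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exposed}]
By Lemma~\ref{lem:posterior}(ii), we may generate $(g,X_0)$ from the planted law, at the price of changing the expectation by $o(1)\,p$. Condition on $X_0$ and the random seed. The function $f_0$ is not random, so control variate queries in the reference run reveal nothing. The answer to a data query $(i,x)$ is determined by the derivatives of $G_i'$ at $x/\eta$ of orders $0,\dots,r$. We call the collection of these derivatives, over all earlier data queries, the \emph{history}. It determines the next query.

Call observation $i$ \emph{light} at a given query if it has been the subject of at most $1/\beta$ earlier data queries. We first show that the following event has probability $1-o(1)$.
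\begin{quote}
$\mathcal E$: For each query, at a point $x$ say, and each observation $i$ that is light at that query, if $x$ is at distance more than $R$ from $X_0$ and from all earlier queries of observation $i$, then $g_i(x)\ge-\tau$.
\end{quote}

For each $i$, list the derivatives of $G_i'$ in the order in which they enter the history. Orthonormalize these linear functionals with respect to the covariance of $G$ by the Gram--Schmidt procedure, discarding any that lies in the span of its predecessors. Let $\xi_{i1},\xi_{i2},\dots$ be the resulting values. Each functional is determined by the values seen before it. By induction and the usual formula for Gaussian conditioning, each $\xi_{il}$ is standard normal given those values, and the conditional law of the fields given the history is the same as if the query points had been fixed in advance. In particular, given the history, $G_i'(x/\eta)$ is normal with variance at most one and mean $\sum_lc_l\xi_{il}$. Here $\sum_lc_l^2$ is the variance considered in Lemma~\ref{lem:extrapolate}, with $y=x/\eta$ and with the earlier queries of observation $i$, divided by $\eta$, as the points $y_a$.

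Let $\Gamma_i$ be the sum of the $\xi_{il}^2$ that arise from the first $\lfloor1/\beta\rfloor$ queries of observation $i$. Each query contributes at most $(p+1)^r\le p^{2r}$ terms, so $\E\Gamma_i\le p^{2r}/\beta$. By Markov's inequality and \eqref{eq:beta},
\[
\Pr\big(\max_i\Gamma_i>p^{2r+2}\big)\le\frac{n}{\beta p^2}\le\frac1p .
\]
Consider a pair $(x,i)$ as in the definition of $\mathcal E$. Since $1/\beta\le T\sqrt\kappa$, Lemma~\ref{lem:extrapolate} applies. If $\Gamma_i\le p^{2r+2}$, then the Cauchy--Schwarz inequality shows that the conditional mean of $G_i'(x/\eta)$ lies in $[-1,1]$. For any history for which this mean lies in $[-1,1]$, the conditional probability that $G_i'(x/\eta)<-\tau/(2s)$ is at most $\exp(-(p^{1/5}/2-1)^2/2)$, by \eqref{eq:sizes}. There are at most $n(Q+N)\le p$ pairs. Hence, with probability $1-o(1)$, all the pairs satisfy $sG_i'(x/\eta)\ge-\tau/2$. Also, $\|x-X_0\|>R$ implies $K(X_0,x)\le\exp(-(\log^2p)/2)\le1/8$. Therefore $g_i(x)=sG_i'(x/\eta)-4\tau K(X_0,x)\ge-\tau$, which proves that $\Pr(\mathcal E)=1-o(1)$.

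Suppose now that $\mathcal E$ holds, and let $x$ be an open query point with $\|x-X_0\|>R$. At most $Q\beta\le n/4$ observations are not light. By \eqref{eq:open}, at least $n/4$ light observations satisfy $g_i(x)<-\tau$. By $\mathcal E$, each of them has been queried within distance $R$ of $x$. The closed ball of radius $R$ around any open query point thus contains either $X_0$ or at least $n/4$ data queries.

Choose a maximal set of open query points whose pairwise distances exceed $2R$, and call its elements \emph{centers}. The closed balls of radius $R$ around the centers are disjoint, so there are at most $1+4Q/n$ centers. By maximality, each open query point $x$ is within distance $2R$ of some center $\bar x$. If $x_j\ge b$, then
\[
\bar x_j\ge b-1/\lambda\qquad\text{or}\qquad|x_j-\bar x_j|>1/\lambda .
\]
For each center, the first alternative holds for at most $U(\bar x)\le3\beta p$ coordinates, by \eqref{eq:open}. For each query point, the second holds for at most $4\lambda^2R^2$ coordinates. By \eqref{eq:beta} and \eqref{eq:budget}, the number of exposed coordinates is thus at most
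\[
3\beta p\Big(1+\frac{4Q}{n}\Big)+4\lambda^2R^2(Q+N)\le\Big(0.0015+\frac1{\log p}\Big)p .
\]
Outside $\mathcal E$ it is at most $p$. Its expectation is therefore at most $(0.0015+o(1))p\le p/500$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}

Let $c\coloneqq10^{-6}/C_*$, so that the claimed lower bound equals $10^{-6}n/\beta$. Suppose, for a contradiction, that $\CC<10^{-6}n/\beta$.

We first select two problems. Let $A_j\coloneqq\{x:x_j>b\}$, and let $\psi(g,j)$ be the conditional probability, given $g$, that coordinate $j$ is exposed. Draw $j$ uniformly from $\{1,\dots,p\}$, independently of $g$. By Lemma~\ref{lem:exposed} and Markov's inequality, $\psi(g,j)\le1/100$ with probability at least $4/5$. By Lemma~\ref{lem:posterior}(i), Markov's inequality and $T\le p^{1/8}$, the differences $|\pi_0(A_j)-\nu_0(A_j)|$ and $|\pi_j(A_j)-\nu_j(A_j)|$ are both at most $10^{-4}/T$ with probability $1-o(1)$. Using also Lemmas~\ref{lem:wall} and~\ref{lem:admissible} and \eqref{eq:beta}, we can fix a pair $(g,j)$ such that problems $0$ and $j$ are admissible and
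\begin{equation}\label{eq:pair}
\psi(g,j)\le\frac1{100},\qquad\pi_0(A_j)\le\frac{0.001}{T},\qquad\frac{0.39}{T}\le\pi_j(A_j)\le\frac12 .
\end{equation}

Next we check that $\pi_0$ is a valid warm start distribution for both problems. Let $Z_0\coloneqq\int e^{-V_0}$ and $Z_j\coloneqq\int e^{-V_j}$. We have $V_j\le V_0$, with equality outside $A_j$. Hence $Z_j/2\le Z_j\pi_j(A_j^c)\le Z_0$, and
\[
\frac{d\pi_0}{d\pi_j}=\frac{Z_j}{Z_0}e^{V_j-V_0}\le2 .
\]

Run the algorithm on problems $0$ and $j$ with the same starting point $X_0\sim\pi_0$ and the same seed. Since $Q+1>10^{-4}n/\beta$, Markov's inequality shows that the run on problem $0$ makes more than $Q$ data queries with probability at most $1/100$. Otherwise it coincides with the reference run. The difference $f_0-f_j=\chi(x)\Delta(x_j)$ vanishes in a neighborhood of any point that is not open or has $x_j<b$. If, in addition, coordinate $j$ is not exposed, it follows by induction over the queries that the two runs receive the same answers and return the same output. By \eqref{eq:pair},
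\begin{equation}\label{eq:close}
\text{the laws of the two outputs are within total variation distance }1/50 .
\end{equation}

Put $z\coloneqq b/\sqrt{2n}$, so that $A_j=\{\theta_j>z\}$. Suppose that the algorithm has property (i). Among $T$ independent posterior draws, the probability that at least one has $\theta_j>z$ is at most $0.001$ in problem $0$ and at least $1-e^{-0.39}>0.32$ in problem $j$. For the outputs of the algorithm, the probabilities of this event then differ by at least $0.32-0.001-0.2>1/50$. This contradicts \eqref{eq:close}.

Suppose instead that it has property (ii). In problem $0$, Markov's inequality for the squared error gives
\[
\Pr\Big(\wh P_j(z)>\frac{0.1}T\Big)\le\frac{0.001}{10\,(0.099)^2}<0.02 .
\]
In problem $j$, put $a\coloneqq T\pi_j(A_j)\ge0.39$. Since $a/(a-0.1)^2$ is decreasing for $a>0.1$,
\[
\Pr\Big(\wh P_j(z)\le\frac{0.1}T\Big)\le\frac{a}{10\,(a-0.1)^2}\le\frac{0.39}{10\,(0.29)^2}<0.47 .
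\]
The laws of the outputs are thus more than $1/2$ apart in total variation, which again contradicts \eqref{eq:close}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For part (i), apply Theorem~\ref{thm:main}(i) with $T=N=1$. Admissible problems satisfy Assumption~\ref{ass:concave}, and their mode is the origin, so supplying it gives no information. Passing to a marginal does not increase the total variation distance.

For part (ii), let $\kappa\to\infty$ with $n\coloneqq\lceil\kappa^{v/(1-u)}\rceil$ and $p\coloneqq\lceil(n\kappa)^8\rceil$. Then $n^u\kappa^v\le n$ and $p=O(\kappa^{8(1-u+v)/(1-u)})$. Part (i) gives $n\sqrt\kappa=O(n\kappa^\gamma p^\delta)$, and comparing the powers of $\kappa$ proves the claim.
\end{proof}

\end{document}
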